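\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{mainthm}{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\MT}{\mathrm{MT}_n}
\newcommand{\D}{\mathcal D}
\newcommand{\Q}{\mathfrak Q}
\newcommand{\bA}{\mathbf A}
\newcommand{\eps}{\varepsilon}

\title[Sharp stability of the Moser--Trudinger inequality]{Sharp stability of the Moser--Trudinger inequality in every dimension: the function and the domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the optimal stability exponents for the critical Moser--Trudinger inequality in $W_0^{1,n}$, for every $n\geq2$. On a ball, the deficit of a normalized function is comparable to an explicit gradient distance from the extremal, which is unique up to sign. In particular, it controls the $n$-th power of the $W^{1,n}$ distance. This is the analogue for $p=n$ of the Figalli--Zhang theorem for the Sobolev inequality. On an arbitrary open set of finite measure, the deficit relative to Moser's universal constant controls the square of the Fraenkel asymmetry and the $2n$-th power of the distance to the extremal of a ball. On compact subsets of that ball the exponent returns to $n$. None of these exponents can be lowered. The proofs use no computer assistance.
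\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq2$, $q=n/(n-1)$ and $\alpha_n=n|\mathbb S^{n-1}|^{1/(n-1)}$. Call a pair $(\Omega,u)$ \emph{admissible} if $\Omega\subset\R^n$ is open, $0<|\Omega|<\infty$, $u\in W_0^{1,n}(\Omega)$ and $\|\nabla u\|_n\leq1$. Functions are always extended by zero. Sharpening Trudinger's embedding \cite{Tr}, Moser \cite{Mo} proved that
\begin{equation}\label{eq:MT}
 \MT:=\sup_{(\Omega,u)\ \mathrm{admissible}}\frac1{|\Omega|}\int_\Omega e^{\alpha_n|u|^q}\dd x<\infty .
\end{equation}
By symmetrization and scaling, the supremum does not change if $\Omega$ is a fixed ball, and there it is attained by the theorem of Carleson and Chang \cite{CC}. We ask how close $(\Omega,u)$ must be to an optimal pair when the deficit
\[
 \delta(\Omega,u):=\MT-\frac1{|\Omega|}\int_\Omega e^{\alpha_n|u|^q}\dd x
\]
is small.

\subsection*{Stability of sharp inequalities}
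For the Sobolev inequality in $\dot W^{1,p}(\R^n)$, $1<p<n$, the answer is known. Bianchi and Egnell \cite{BE} treated $p=2$. After work of Cianchi, Fusco, Maggi and Pratelli \cite{CFMP} and of Figalli and Neumayer \cite{FN}, Figalli and Zhang \cite{FiZ} obtained the optimal exponent $\max\{2,p\}$ for the gradient distance. These results rest on explicit extremals, and for $p=n$ no formula for an extremal is known.

For the disk, Li and Sun \cite{LS} recently proved uniqueness, nondegeneracy and quadratic stability. They reduce the problem to the sign of a slope along a curve of solutions, and they verify this sign by interval arithmetic. Their paper also discusses an earlier stability statement for the disk by Andrade, de Oliveira, do \'O, Macedo and Ratzkin. Singular weights and the whole plane are studied in \cite{GL,CZZ}. To our knowledge, sharp stability of \eqref{eq:MT} was open for $n\geq3$, and was open in every dimension when the domain varies.

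\subsection*{The ball}
Let $U_B$ denote the positive extremal on a ball $B$; its uniqueness is part of the first theorem. For a measurable set $A$ put
\[
 \D_B(u;A):=\int_A\Bigl(|\nabla U_B|^{n-2}|\nabla(u-U_B)|^2+|\nabla(u-U_B)|^n\Bigr)\dd x .
\]
Like the deficit, this quantity is invariant under dilations.

\begin{mainthm}\label{thm:A}
Let $n\geq2$ and let $B\subset\R^n$ be a ball. The extremals on $B$ are exactly $\pm U_B$, where $U_B$ is positive and radial. There is $C=C(n)$ such that every admissible pair $(B,u)$ satisfies
\[
 \min_\pm\|\nabla(u\mp U_B)\|_n^n\leq\min_\pm\D_B(\pm u;B)\leq C\,\delta(B,u).
\]
If $\|\nabla u\|_n=1$, then also $\delta(B,u)\leq C\min_\pm\D_B(\pm u;B)$. The exponent $n$ cannot be lowered.
\end{mainthm}

The uniqueness statement is the conjecture of Adimurthi, Karthik and Giacomoni recorded in \cite{LS}.

\subsection*{General domains}
Let $B_\Omega$ be a ball of measure $|\Omega|$ that minimizes $|\Omega\triangle B_\Omega|$, and let $\mathcal A(\Omega)=|\Omega\triangle B_\Omega|/|\Omega|$ be the Fraenkel asymmetry. We write $RB$ for the ball concentric with $B$ whose radius is $R$ times that of $B$.

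\begin{mainthm}\label{thm:B}
Let $n\geq2$, let $(\Omega,u)$ be admissible, and put $B=B_\Omega$. After replacing $u$ by $-u$ if necessary, the following hold.
\begin{enumerate}
\item $\mathcal A(\Omega)^2+\|\nabla(u-U_B)\|_{L^n(\R^n)}^{2n}\leq C(n)\,\delta(\Omega,u)$.
\item For every $0<R<1$,
\[
 \|\nabla(u-U_B)\|_{L^n(RB)}^n\leq\D_B(u;RB)\leq C(n,R)\,\delta(\Omega,u).
\]
\end{enumerate}
None of the exponents $2$, $2n$ and $n$ can be lowered.
\end{mainthm}

Thus freeing the domain doubles the exponent, and the loss does not affect the interior of the ball. No regularity or boundedness of $\Omega$ is assumed. The constants are not explicit. We do not study uniqueness of the maximizers on a fixed domain other than a ball.

The bound for $\mathcal A(\Omega)$ follows the scheme of Brasco, De Philippis and Velichkov \cite{BDV}: the Kohler-Jobin rearrangement \cite{Br} reduces it to a theorem of Fusco and Zhang \cite{FuZ} on torsion. The closest precedent for part~(2) is the stability of the first Dirichlet eigenfunction of the Laplacian, proved by Allen, Kriventsov and Neumayer \cite{AKN} through free boundary regularity. Our operator is nonlinear and degenerate, and we use a Caccioppoli inequality and duality instead.

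\subsection*{Organization}
Section~\ref{sec:radial} proves that the energy of the radial solutions has positive slope whenever it is at most one. Section~\ref{sec:second} deduces nondegeneracy. Section~\ref{sec:fixed} compares an admissible pair with a fixed ball, and Section~\ref{sec:general} treats general domains and the optimality of the exponents.

From now on $B$ is the unit ball, $B_r=rB$, and $G(s)=e^{\alpha_n|s|^q}-1$. The function $G$ is convex.

\section{The radial problem}\label{sec:radial}

\subsection{The curve of solutions}
For a radial $u$ on $B$ put $w(t)=\alpha_n^{1/q}u(e^{-t/n})$. Then
\[
 \|\nabla u\|_n^n=\int_0^\infty|w'|^n\dd t,\qquad
 \frac1{|B|}\int_Be^{\alpha_n|u|^q}=\int_0^\infty e^{|w|^q-t}\dd t .
\]
Let $f(w)=w^{q-1}e^{w^q}$. A nonnegative decreasing extremal solves $-(w'^{\,n-1})'=\mu f(w)e^{-t}$ with $\mu>0$. Since $w'\in L^n$ gives $w^q=o(t)$, the derivative $w'$ decays exponentially and $w$ has a finite limit $\beta>0$. After a translation in $t$ we may take $\mu=1$, so that
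\begin{equation}\label{eq:ode}
 w'(t)^{n-1}=\int_t^\infty f(w)e^{-\tau}\dd\tau,\qquad w(\infty)=\beta .
\end{equation}
In the variable $\xi=e^{-t/(n-1)}$ this reads
\[
 \frac{\dd w}{\dd\xi}=-(n-1)\Bigl((n-1)\int_0^1f(w(\xi\tau))\tau^{n-2}\dd\tau\Bigr)^{1/(n-1)}.
\]
By the contraction principle, \eqref{eq:ode} has a unique solution for each $\beta>0$, and it is analytic in $(\xi,\beta)$ near $\xi=0$. It is increasing and concave in $t$, and it continues backward to a zero $t_\beta$. Set
\[
 I=w',\quad V=e^{w^q-t},\quad X=\int_t^\infty V,\quad
 \mathcal E=\int_t^\infty I^n,\quad m=\int_t^\infty w^qV .
\]
Differentiation shows that $X=I^n+V$ and $m=wI^{n-1}+\mathcal E$. The total energy is $E(\beta):=\mathcal E(t_\beta)=m(t_\beta)$. Since $\dd t/\dd w=1/I$ and $\dd(I^n)/\dd w=-qf(w)e^{-t}$, all these quantities are $C^1$ functions of $(w,\beta)$ up to $w=0$.

\subsection{An autonomous system}
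Define
\begin{gather*}
 z=\frac{I^n}X,\qquad \zeta=\log\frac z{1-z},\qquad \omega=(n-1)(1-z),\\
 h=\frac{w^{q-1}X}{I^{n-1}},\qquad k=n(1-h),\qquad \sigma=\frac{nI}{kw}-\omega .
\end{gather*}
The variable $z$ corresponds to the H\"older quotient $Z_f$ of the dual problem in \cite{LS}. By \eqref{eq:ode}, $1/h$ is the mean of $(w(\tau)/w(t))^{q-1}$ over $\tau>t$ for the measure $V\dd\tau/X$. Hence $0<k<n$, and $k\to n$ as $t\to t_\beta$. Expanding this mean to first order in $\xi$ gives
\begin{equation}\label{eq:top}
 k\sim I/\beta,\qquad z\sim\beta^qk,\qquad \omega\to n-1,\qquad \sigma\to1\qquad(t\to\infty).
\end{equation}
Moreover $z/k$, $\sigma$ and $m$ are analytic in $(k,\beta)$ near $k=0$. We also note that
\begin{equation}\label{eq:alg}
 wI^{n-1}=(hz)^{n-1},\qquad \sigma+\omega=\frac{nhz}{kw^q}.
\end{equation}

A dot denotes the derivative in $s=-t/(n-1)$, which runs from the center of the ball to its boundary. We have
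\[
 (\log I)^{\textstyle\cdot}=\frac{\omega h}{n-1},\qquad
 (\log w)^{\textstyle\cdot}=-(n-1)\frac Iw,\qquad
 (\log X)^{\textstyle\cdot}=\omega .
\]
These give the first three equations below, as well as $(\log(\sigma+\omega))^{\textstyle\cdot}=(k-1)(\sigma+\omega)+qh\omega$, from which the fourth follows:
\begin{equation}\label{eq:sys}
 \dot k=hk\sigma,\quad \dot\zeta=1-k,\quad \dot\omega=(k-1)z\omega,\quad
 \dot\sigma=(k-1)\sigma^2+\omega b .
\end{equation}
Here
\[
 b:=a\sigma+1-k+k\omega,\qquad a=a(k):=1+(1+\kappa)(k-1),\qquad \kappa:=\frac{n-2}{n-1}.
\]
With $\phi(k):=kh^{n-1}$, $\Pi:=\omega z^{n-1}$ and $\gamma:=m-z^{n-1}$, we obtain
\begin{equation}\label{eq:mass}
 (\sigma\phi)^{\textstyle\cdot}=\omega\phi\,b,\qquad \dot m=\Pi h^n,\qquad
 \dot\gamma=\Pi(h^n+k-1)>0 .
\end{equation}
In particular $\gamma>0$. Finally, put
\begin{equation}\label{eq:theta}
 \theta:=\frac{\Pi}{1-z^{n-1}}=\frac{n-1}{z^{-1}+\dots+z^{-(n-1)}}\geq z^{n-1}\geq1-\omega .
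\end{equation}
The function $\theta$ is increasing in $z$.

\subsection{The effect of the energy constraint}
We shall show that $E(\beta)\leq1$ forces $b>0$. This needs one elementary estimate.

\begin{lemma}\label{lem:num}
Let $1<k_1<n$ and, with $h=1-k/n$, put
\begin{gather*}
 \Psi=\frac{(k_1-1)\phi(k_1)}{a(k_1)\phi(1)},\\
 J=\frac1{\phi(1)}\Bigl(\int_{1/3}^1(h^n+k-1)h^{n-2}\dd k+\int_1^{k_1}h^{2n-2}\dd k\Bigr).
\end{gather*}
Then $\Psi\leq5/18$ and $\Psi<J$.
\end{lemma}

\begin{proof}
Let $g=h(k_1)^{n-1}/\phi(1)\in(0,1)$ and $L(g)=0.316-\frac3{16}g^2$. We prove that $\Psi<L(g)<J$.

With $j=n-1$, four terms of the binomial expansion give
\[
 e>\frac1{\phi(1)}=\Bigl(1+\frac1j\Bigr)^j\geq\frac83-\frac1j+\frac1{3j^2}\geq\frac{4(2j+1)}{3(j+1)} .
\]
Hence $\frac n{(2n-1)\phi(1)}\geq\frac43$ and $\frac{n-1}{2n-1}\phi(1)\leq\frac3{16}$. Since $\phi'=(1-k)h^{n-2}$ and $h^n+k-1\leq k^2/2$,
\begin{align*}
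 J&\geq\frac1{\phi(1)}\Bigl(\frac n{2n-1}\bigl(1-h(k_1)^{2n-1}\bigr)-\phi(1)-\frac1{162}\Bigr)\\
 &\geq\frac13-\frac3{16}g^2-\frac e{162}>L(g).
\end{align*}

Next, $y:=k_1-1=\int_g^1r^{-\kappa}\dd r$ satisfies $1-g\leq y\leq(1-\kappa)(1-g)+\kappa\log\frac1g$. Therefore
\[
 \Psi=\frac{gy}{1+\kappa y/(1+y)}
 \leq g\,\frac{(1-\kappa)(1-g)+\kappa\log\frac1g}{(1-\kappa)+\kappa\frac{3-2g}{2-g}}
 \leq\max\{g(1-g),\Psi_1\},
\]
where $\Psi_1=\frac{2-g}{3-2g}\,g\log\frac1g$. We have $g(1-g)<L(g)$, because $g-\frac{13}{16}g^2\leq\frac4{13}$. For $\Psi_1$ there are three ranges.

For $g\leq\frac12$ we have $\Psi_1\leq\frac3{4e}<0.276$, which is less than $L(g)$ when $g\leq0.4$.

For $0.4\leq g\leq0.7$ we use $g\log\frac1g+0.4g\leq e^{-0.6}<0.55$. It gives
\[
 (3-2g)(L(g)-\Psi_1)>-0.152+0.718g-0.9625g^2+0.375g^3 .
\]
This cubic is concave on $[0.4,0.7]$, and its values at the endpoints are $0.0052$ and $0.0076$.

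For $g\geq0.7$, with $d=1-g$, we have $\log\frac1g\leq d\bigl(1+\frac d{2(1-d)}\bigr)\leq d\bigl(1+\frac d{1+d}\bigr)$. Thus $\Psi_1\leq g(1-g)$.

Finally, $\Psi<0.276<5/18$ for $g\leq\frac12$, and $\Psi<L(\frac12)<5/18$ for $g\geq\frac12$.
\end{proof}

\begin{lemma}\label{lem:b}
If $E(\beta)\leq1$, then $b>0$ and $\sigma>0$ on $(t_\beta,\infty)$.
\end{lemma}

\begin{proof}
By \eqref{eq:top}, $b\to1/(n-1)$ as $s\to-\infty$. As long as $b>0$, the product $\sigma\phi$ increases, so $\sigma>0$ and $k$ increases. Suppose that $b$ has a first zero $s_1$, and mark values at $s_1$ by the index $1$.

\emph{Step 1: $k_1>1$.} If $k_1\leq1$, then $b_1=0$ forces $0<-a_1<1-k_1$ and $\sigma_1>1$. At $s_1$ we then have $a\dot\sigma\geq0$ and
\[
 \dot b=a\dot\sigma+\dot k\bigl((1+\kappa)\sigma-1+\omega\bigr)+k\dot\omega
 >k\omega\bigl(h\sigma-z(1-k)\bigr)>0 .
\]
This is impossible at a first zero.

\emph{Step 2: bounds up to $s_1$.} From $a_1\sigma_1=k_1-1-k_1\omega_1$ we get $\omega_1<1-1/n$ and
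\begin{equation}\label{eq:speed}
 \sigma\phi\leq\sigma_1\phi(k_1)\leq(1-\omega_1)\phi(1)\Psi\qquad(s\leq s_1).
\end{equation}
For $\frac13\leq k\leq1$, Bernoulli's inequality gives $\phi(k)\geq\phi(\frac13)\geq\frac59\phi(1)$. Hence $\sigma\leq\frac12$ there, by Lemma~\ref{lem:num}.

On the other hand, $\sigma>\frac12$ on the initial interval where $k\leq1$ and $\omega\geq\frac12$. Indeed, at a first point of that interval with $\sigma=\frac12$ we would have $b\geq\frac a2+1-k\geq\frac12$, and so $\dot\sigma>0$. Thus $\omega<\frac12$ for $\frac13\leq k\leq1$.

It follows that $\omega\leq1-1/n$ for $\frac13\leq k\leq k_1$. In this range $\Pi$ is increasing in $\omega$, and $\omega$ is smallest at $k=1$. Marking values at $k=1$ by a star, we obtain from \eqref{eq:theta}
\begin{equation}\label{eq:Pi}
 \Pi\geq\Pi_*\geq(1-\omega_1)(1-z_*^{n-1})\qquad(\tfrac13\leq k\leq k_1).
\end{equation}

\emph{Step 3: the energy.} We have $E(\beta)\geq m_1=z_*^{n-1}+\gamma_*+(m_1-m_*)$ and $\dd s=h^{n-2}\dd k/(\sigma\phi)$. By \eqref{eq:mass}, \eqref{eq:speed}, \eqref{eq:Pi} and Lemma~\ref{lem:num},
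\[
 E(\beta)-1\geq(1-z_*^{n-1})(J/\Psi-1)>0,
\]
a contradiction.
\end{proof}

\subsection{The slope and uniqueness}
At fixed $t$, integration by parts gives $\partial_\beta\mathcal E=(n-1)\partial_\beta X-nI^{n-1}\partial_\beta w$. Together with $\mathcal E'=-I^n$, this yields an identity of one-forms in $(t,\beta)$:
\begin{equation}\label{eq:form}
 \dd\mathcal E=(n-1)(\dd X+X\dd t)-nI^{n-1}\dd w=(n-1)I^n\dd\zeta-kI^{n-1}\dd w .
\end{equation}
The second form follows from the first by substituting $t=w^q-\log V$.

\begin{proposition}\label{prop:slope}
If $E(\beta)\leq1$, then $E'(\beta)>0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:b}, $k$ is a coordinate along the solution. Let $D$ be the derivative in $\beta$ at fixed $k$, and put $H=D\zeta$ and $K=-D\log\sigma$. Writing \eqref{eq:sys} with $k$ as the independent variable and applying $D$, we find
\[
 \dot H=(1-k)K,\qquad
 \dot K=\frac{\omega z(b+k\omega)}\sigma H-\frac{\omega(2b-a\sigma)}\sigma K .
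\]
As $s\to-\infty$, \eqref{eq:top} gives $H\to q/\beta$, $K\to0$ and $\omega(2b-a\sigma)/\sigma\to n$. Since $b>0$, variation of constants shows that $K>0$ as long as $H>0$. On that interval $(\theta H)^{\textstyle\cdot}$ has the sign of $1-k$.

Since $D(z^{n-1})=\Pi H$, the following two expressions agree:
\[
 \mathcal G:=D\gamma+\theta H\gamma=Dm-\theta H(1-m).
\]
We have $D\log(\Pi/\sigma)=K+(\omega-z)H$. Put $P=K+(\theta+\omega-z)H$, which is positive by \eqref{eq:theta} as long as $H>0$. Then \eqref{eq:mass} gives
\[
 \dot{\mathcal G}=P\dot\gamma+(\theta H)^{\textstyle\cdot}\,\gamma
 =P\dot m-(\theta H)^{\textstyle\cdot}\,(1-m).
\]
The first form is positive for $k\leq1$. The second is positive for $k\geq1$, because $m\leq E(\beta)\leq1$. Thus $\mathcal G$ increases strictly from $\mathcal G(-\infty)=0$ as long as $H>0$.

Suppose that $H$ has a first zero. There $Dz=0$ and $D\sigma\leq0$, so \eqref{eq:alg} gives $D(wI^{n-1})=0$ and $Dw\geq0$. By \eqref{eq:form},
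\[
 \mathcal G=D\mathcal E=-kI^{n-1}Dw\leq0,
\]
a contradiction. Hence $H>0$ throughout, and $Dm\geq\mathcal G$.

By \eqref{eq:alg}, $h^{n-1}$ is a $C^1$ coordinate up to $w=0$. Therefore $Dm\to E'(\beta)$ as $k\to n$, and $E'(\beta)>0$.
\end{proof}

\begin{corollary}\label{cor:unique}
The extremals on $B$ are $\pm U$, where $U$ is positive and radial.
\end{corollary}

\begin{proof}
Every zero of $E-1$ has positive derivative, so there is at most one. Hence there is exactly one nonnegative decreasing radial extremal $U$, and $U'<0$ on $(0,1]$. If $u$ is any extremal, the rearrangement of $|u|$ is $U$, and equality holds in the P\'olya--Szeg\H o inequality. Since $\nabla U\neq0$ almost everywhere in $B$, the theorem of Brothers and Ziemer \cite{BZ} shows that $|u|$ is a translate of $U$. Thus $|u|=U$, and $u=\pm U$.
\end{proof}

\section{The second variation}\label{sec:second}

Let $\bA(\xi)=|\xi|^{n-2}\xi$. The extremal satisfies
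\[
 -\operatorname{div}\bA(\nabla U)=\lambda G'(U)\ \text{ in }B,\qquad \lambda^{-1}=\int_BUG'(U),
\]
and $\varrho:=|\nabla U|^{n-2}\asymp|x|^\kappa$ on $B$. Put $p_0=2n/(n+1)$. Since $\varrho^{-n}\in L^1(B)$, H\"older's inequality gives
\begin{equation}\label{eq:holder}
 \|\nabla\psi\|_{L^{p_0}(B_r)}^2\leq C\int_{B_r}\varrho|\nabla\psi|^2\qquad(r\leq1).
\end{equation}
Let $\mathcal W$ be the space of $\psi\in W^{1,p_0}(B)$ with finite norm $(\int_B\varrho|\nabla\psi|^2)^{1/2}+\int_{\partial B}|\psi|$, and let $\mathcal H$ be its subspace of functions with zero trace.

The space $\mathcal W$ embeds into $L^{2n/(n-1)}(B)$, and compactly into $L^2(B)$. It also embeds compactly into $L^2(B,U^{q-2}\dd x)$. Indeed, the $L^2$ norms on spheres near $\partial B$ are uniformly controlled, and $U^{q-2}\asymp(1-r)^{q-2}$ is integrable in $r$. Note that $G''(U)\asymp U^{q-2}$.

For $n\geq3$, Hardy's inequality $\int\varrho|x|^{-2}\psi^2\leq C\int\varrho|\nabla\psi|^2$ holds on $\mathcal H$. For all $n\geq2$, the space $C_c^\infty(B\setminus\{0\})$ is dense in $\mathcal H$. Define
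\begin{gather*}
 \Q(\varphi,\psi)=\int_BD\bA(\nabla U)\nabla\varphi\cdot\nabla\psi-\lambda\int_BG''(U)\varphi\psi,\\
 \mathcal T=\Bigl\{\psi\in\mathcal H:\int_BG'(U)\psi=0\Bigr\}.
\end{gather*}
The next proof follows the scheme used for $n=2$ in \cite{LS}.

\begin{proposition}\label{prop:nondeg}
The form $\Q$ is coercive on $\mathcal T$.
\end{proposition}

\begin{proof}
The second-order condition at the maximizer $U$, applied in $C_c^\infty(B\setminus\{0\})$ and extended by density, gives $\Q\geq0$ on $\mathcal T$. The potential term is compact. It therefore suffices to show that $\psi\in\mathcal T$ and $\Q(\psi,\psi)=0$ imply $\psi=0$. The spherical mean of $\psi$ and the remainder are $\Q$-orthogonal elements of $\mathcal T$, so we treat them separately.

\emph{Step 1: nonradial modes.} The functions $U'x_i/r$ solve the linearized equation. Writing $\psi=U'\eta$ and integrating by parts, we get for $\psi\in C_c^\infty(B\setminus\{0\})$
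\[
 \Q(\psi,\psi)=\int_B\varrho\,U'^2\Bigl((n-1)\eta_r^2+\frac{|\nabla_{\mathbb S^{n-1}}\eta|^2-(n-1)\eta^2}{r^2}\Bigr).
\]
If $\psi$ has zero spherical means, the Poincar\'e inequality on the sphere gives $\Q(\psi,\psi)\geq\int\varrho\,U'^2\eta_r^2$. This extends by density to all such $\psi\in\mathcal H$. So $\Q(\psi,\psi)=0$ implies $\eta_r=0$. Since $\psi$ has zero trace and $U'(1)\neq0$, we get $\psi=0$.

\emph{Step 2: the radial mode.} In the variable $t$, put
\[
 \mathcal L\psi=(n-1)(I^{n-2}\psi')'+f'(w)e^{-t}\psi .
\]
A radial null vector of $\Q$ in $\mathcal T$ satisfies $\mathcal L\psi=cf(w)e^{-t}$ for some $c\in\R$. Differentiating \eqref{eq:ode} gives $\mathcal LI=f(w)e^{-t}$ and $\mathcal L\partial_\beta w=0$. A homogeneous solution independent of $\partial_\beta w$ has a nonzero Wronskian with it, so its derivative is of order $I^{2-n}$ at infinity and its energy is infinite. Hence $\psi$ is a combination of $\partial_\beta w$ and $I$, and the boundary condition gives $\psi=c_1(\partial_\beta w+t_\beta'I)$.

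Using \eqref{eq:form} along the curve $t=t_\beta$, the constraint becomes
\[
 0=q\int_{t_\beta}^\infty f(w)e^{-t}\psi\dd t
 =c_1\bigl(\partial_\beta X+t_\beta'I^n\bigr)\big|_{t=t_\beta}=\frac{c_1E'(\beta)}{n-1}.
\]
By Proposition~\ref{prop:slope}, $c_1=0$.
\end{proof}

\section{Comparison with a fixed ball}\label{sec:fixed}

In this section $(\Omega,u)$ is admissible and $|\Omega|=|B|$. We write
\[
 \delta=\delta(\Omega,u),\quad \mathfrak a=|\Omega\setminus B|,\quad \varphi=u-U,\quad
 \D=\D_B(u;\R^n),\quad \mathfrak t=\int_{\partial B}|u| .
\]

\begin{proposition}\label{prop:fixed}
$\min_\pm\D_B(\pm u;\R^n)\leq C(n)(\delta+\mathfrak a)$.
\end{proposition}

\subsection{Compactness}
We use the following alternative of Lions \cite[Theorem~I.6]{Li}. A sequence $v_j$ in the unit ball of $W_0^{1,n}(B)$ has a subsequence along which either $G(v_j)$ is bounded in some $L^p$ with $p>1$, or $v_j\rightharpoonup0$ and $|\nabla v_j|^n$ tends to a Dirac mass. For radial decreasing $v_j$, Carleson and Chang \cite{CC} showed that in the second case the upper limit of the functional in \eqref{eq:MT} is at most $1+e^{1+1/2+\dots+1/(n-1)}$, and that this number is smaller than $\MT$.

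\begin{lemma}\label{lem:compact}
If $\delta_j+\mathfrak a_j\to0$ for a sequence of pairs $(\Omega_j,u_j)$, then a subsequence of $\nabla u_j$ converges in $L^n(\R^n)$ to $\nabla U$ or to $-\nabla U$.
\end{lemma}

\begin{proof}
The rearrangements of $|u_j|$ form a maximizing sequence on $B$. By the results just recalled and equimeasurability, $G(u_j)$ is bounded in some $L^p(\R^n)$, $p>1$, along a subsequence. We may assume that $u_j\to u$ weakly in $W^{1,n}(\R^n)$ and almost everywhere. Since $\mathfrak a_j\to0$, we have $u\in W_0^{1,n}(B)$ and $\int G(u_j)\to\int G(u)$. Thus $u=\pm U$ by Corollary~\ref{cor:unique}. As $\|\nabla U\|_n=1$, the convergence is strong.
\end{proof}

\subsection{Expansion of the deficit}
Put
\begin{align*}
 \mathcal R(\xi)&=\tfrac1n|\nabla U+\xi|^n-\tfrac1n|\nabla U|^n-\bA(\nabla U)\cdot\xi,\\
 \mathcal S&=G(u)-G(U)-G'(U)\varphi\geq0 .
\end{align*}
Homogeneity, strict convexity and Taylor's formula give
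\begin{equation}\label{eq:R}
 \mathcal R(\xi)\asymp|\nabla U|^{n-2}|\xi|^2+|\xi|^n .
\end{equation}
The use of both terms in \eqref{eq:R} is modeled on \cite{FiZ}. Integrating along rays outside $B$, we have
\begin{equation}\label{eq:trace}
 \mathfrak t\leq\int_{\Omega\setminus B}|\nabla u|\leq\mathfrak a^{1/q}\D^{1/n}.
\end{equation}
The definition of $\delta$ and the equation for $U$ give
\begin{gather}
 \int G'(U)\varphi=-|B|\delta-\int\mathcal S,\label{eq:lin}\\
 \int\mathcal R(\nabla\varphi)+\frac{1-\|\nabla u\|_n^n}n=\lambda\int\mathcal S+\lambda|B|\delta+O(\mathfrak t).\label{eq:exp}
\end{gather}

Let $\Theta=|\varphi|^{2n}e^{C_0|\varphi|^q}$ with $C_0=C_0(n)$ large. The function $\varphi$ vanishes outside $\Omega\cup B$. So \eqref{eq:MT}, applied to $\varphi/\|\nabla\varphi\|_n$, gives
\begin{equation}\label{eq:Theta}
 \int\Theta\leq C\|\nabla\varphi\|_n^{2n}\leq C\D^2\qquad\text{when $\D$ is small}.
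\end{equation}
For $F(s)=G(s)$ and for $F(s)=sG'(s)$ we have
\begin{equation}\label{eq:taylor}
 |F(u)-F(U)-F'(U)\varphi|\leq C\bigl(\mathbf 1_BU^{q-2}\varphi^2+\mathbf 1_{\Omega\setminus B}+\Theta\bigr).
\end{equation}
Inside $B$ this is Taylor's formula if $|\varphi|\leq U/2$. If $U/2\leq|\varphi|\leq1$, the left side is at most $C|\varphi|^q\leq CU^{q-2}\varphi^2$. The remaining cases are immediate.

\begin{proof}[Proof of Proposition~\ref{prop:fixed}]
Suppose that the estimate fails. Its left side is bounded, so Lemma~\ref{lem:compact} applies to a sequence of counterexamples. After a change of sign we obtain pairs with
\[
 0<\D_j\to0,\qquad \delta_j+\mathfrak a_j=o(\D_j).
\]
By \eqref{eq:trace}, also $\mathfrak t_j=o(\D_j)$. Hence $\psi_j=\varphi_j/\sqrt{\D_j}$ is bounded in $\mathcal W$. A subsequence converges to some $\psi\in\mathcal H$ weakly, almost everywhere in $B$, and strongly in $L^2(B,U^{q-2}\dd x)$.

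By \eqref{eq:Theta}, \eqref{eq:taylor} and generalized dominated convergence,
\[
 \D_j^{-1}\int\mathcal S_j\to\frac12\int_BG''(U)\psi^2 .
\]
Then \eqref{eq:lin} gives $\psi\in\mathcal T$, and \eqref{eq:exp} gives
\begin{equation}\label{eq:limsup}
 \limsup_j\D_j^{-1}\int\mathcal R(\nabla\varphi_j)\leq\frac\lambda2\int_BG''(U)\psi^2 .
\end{equation}
The left side is positive by \eqref{eq:R}, so $\psi\neq0$.

Fix small $r,\tau>0$ and let $E_j=\{x\in B\setminus B_r:|\nabla\varphi_j|\leq\tau\}$. The measure of $(B\setminus B_r)\setminus E_j$ tends to zero, so $\mathbf 1_{E_j}\nabla\psi_j\rightharpoonup\nabla\psi$ in $L^2(B\setminus B_r)$. On $E_j$,
\[
 \mathcal R(\nabla\varphi_j)\geq(\tfrac12-C_r\tau)\,D\bA(\nabla U)\nabla\varphi_j\cdot\nabla\varphi_j .
\]
Use weak lower semicontinuity in \eqref{eq:limsup}, and let first $\tau$ and then $r$ tend to zero. This gives $\Q(\psi,\psi)\leq0$, contrary to Proposition~\ref{prop:nondeg}.
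\end{proof}

\section{General domains}\label{sec:general}

\subsection{The asymmetry}
Put
\[
 T(\Omega)=\sup\Bigl\{\Bigl(\int|v|\Bigr)^q:(\Omega,v)\text{ admissible}\Bigr\}.
\]
Symmetrization and H\"older's inequality in the variable $t$ give $q\alpha_nT(\Omega)\leq|\Omega|^q$, with equality for balls. The quantitative Faber--Krahn inequality of Fusco and Zhang \cite{FuZ}, in the case of the embedding $W_0^{1,n}\subset L^1$, states that
\begin{equation}\label{eq:FZ}
 T(\Omega)^{1-n}\geq T(B_\Omega)^{1-n}\bigl(1+c(n)\mathcal A(\Omega)^2\bigr)
\end{equation}
for open sets of finite measure. For $n=2$ it is due to \cite{BDV}.

\begin{proposition}\label{prop:asym}
Every admissible pair satisfies $\mathcal A(\Omega)^2\leq C(n)\,\delta(\Omega,u)$.
\end{proposition}

\begin{proof}
By \eqref{eq:FZ} it suffices to prove that
\begin{equation}\label{eq:KJ}
 \int G(u)\leq(\MT-1)\bigl(q\alpha_nT(\Omega)\bigr)^{1/q}.
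\end{equation}
We use Kohler-Jobin's construction; see \cite{Br}. By density and Fatou's lemma, we may take $u\not\equiv0$ nonnegative, piecewise affine and compactly supported in $\Omega$. For $0\leq s<M=\max u$ put
\[
 \mu(s)=|\{u>s\}|,\quad \mathfrak e(s)=\int_{\{u=s\}}|\nabla u|^{n-1},\quad
 \tau(s)=\int_s^M\mu^q\mathfrak e^{1-q}.
\]
The ratio $\mu/\mathfrak e$ is essentially bounded, by the isoperimetric inequality. The function $v=\int_s^{\max\{u,s\}}(\mu/\mathfrak e)^{q-1}$ satisfies $\int v=\int|\nabla v|^n=\tau(s)$, so $\tau(s)\leq T(\{u>s\})$. Hence $\nu:=(q\alpha_n\tau)^{1/q}$ satisfies $\nu\leq\mu$ and $\nu(0)^q\leq q\alpha_nT(\Omega)$.

Define
\[
 t(s)=\log\frac{\nu(0)}{\nu(s)},\qquad \Phi(s)=\int_0^s\frac\mu\nu\geq s,\qquad w(t(s))=\alpha_n^{1/q}\Phi(s).
\]
Since $t'=\alpha_n(\mu/\nu)^q\mathfrak e^{1-q}$, we have $\int_0^\infty w'^n\dd t=\int_0^M\mathfrak e\leq1$. As $G'$ is increasing,
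\[
 \int G(u)=\int_0^MG'\mu\leq\int_0^MG'(\Phi)\Phi'\nu
 =\nu(0)\int_0^\infty(e^{w^q}-1)e^{-t}\dd t .
\]
The last integral is at most $\MT-1$, which proves \eqref{eq:KJ}.
\end{proof}

\subsection{The interior estimate}
We return to the notation of Section~\ref{sec:fixed}, with the sign of $u$ chosen so that $\D\leq C(\delta+\mathfrak a)$. Put $\D_r=\D_B(u;B_r)$. In the interior, the dependence on $\mathfrak a$ becomes quadratic.

\begin{proposition}\label{prop:interior}
For $0<R<1$ we have $\D_R\leq C(n,R)(\delta+\mathfrak a^2)$.
\end{proposition}

\begin{proof}
We may assume that $R\geq\frac12$ and that $\eps:=\sqrt\delta+\mathfrak a$ is positive and small. Fix $R_0\in(R,1)$, and put
\[
 \lambda_u^{-1}=\int uG'(u),\qquad \Lambda=\lambda_u-\lambda,\qquad Z=\|\varphi\|_{L^1(B_{R_0})}+|\Lambda| .
\]
From $\D\leq C\eps$, the embeddings of $\mathcal W$, and \eqref{eq:trace}--\eqref{eq:taylor}, we obtain
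\begin{equation}\label{eq:rough}
\begin{gathered}
 \mathfrak t+\int_BU^{q-2}\varphi^2+\int_{\R^n}(\varphi^2+|\varphi|^n)+\Bigl|\int G'(U)\varphi\Bigr|+\Lambda^2\leq C\eps,\\
 \int\Theta\leq C\eps^2 .
\end{gathered}
\end{equation}
We shall prove that $\D_R\leq C(Z^2+\eps^2)$ and that $Z\leq C\eps$.

\emph{Step 1: almost minimality.} Let $\Omega'\supset\Omega$ be open of finite measure and $0\neq v\in W_0^{1,n}(\Omega')$. Convexity of $G$ and \eqref{eq:MT} on $\Omega'$ give
\[
 \int G'(u)\Bigl(\frac v{\|\nabla v\|_n}-u\Bigr)\leq|B|\delta+(\MT-1)|\Omega'\setminus\Omega| .
\]
Multiply by $\lambda_u\|\nabla v\|_n$, and use $y-1\leq(y^n-1)/n$ and $\|\nabla u\|_n\leq1$. This yields
\begin{equation}\label{eq:almost}
 \lambda_u\int G'(u)(v-u)\leq\frac{\|\nabla v\|_n^n-\|\nabla u\|_n^n}n+C\|\nabla v\|_n\bigl(\eps^2+|\Omega'\setminus\Omega|\bigr).
\end{equation}

\emph{Step 2: a Caccioppoli inequality.} Let $R\leq r<r'\leq R_0$. Take $\eta\in C_c^\infty(B_{r'})$ with $0\leq\eta\leq1$, $\eta=1$ on $B_r$ and $|\nabla\eta|\leq2/(r'-r)$. Apply \eqref{eq:almost} to $v=u-\eta\varphi$ and $\Omega'=\Omega\cup B_{r'}$. On $B_{r'}\setminus\Omega$ we have $|\varphi|=U\geq c$, so $|\Omega'\setminus\Omega|\leq C\int_{B_{r'}}\varphi^2$. Using the equation for $U$, we get
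\begin{align*}
 \int_{B_{r'}}\mathcal R(\nabla\varphi)\leq{}&\int_{B_{r'}}\mathcal R\bigl(\nabla((1-\eta)\varphi)\bigr)
 +\int\bigl(\lambda_uG'(u)-\lambda G'(U)\bigr)\eta\varphi\\
 &+\frac C{r'-r}\Bigl(\eps^2+\int_{B_{r'}}\varphi^2\Bigr).
\end{align*}
On $B_{R_0}$ we have $|\varphi|^n+|G'(u)-G'(U)||\varphi|\leq C(\varphi^2+\Theta)$. Thus \eqref{eq:R} and \eqref{eq:rough} give
\[
 \D_r\leq C(\D_{r'}-\D_r)+\frac C{(r'-r)^n}\Bigl(\int_{B_{r'}}\varphi^2+\Lambda^2+\eps^2\Bigr).
\]
By \eqref{eq:holder}, the Sobolev inequality and interpolation between $L^1$ and $L^{2n/(n-1)}$,
\[
 \int_{B_{r'}}\varphi^2\leq\tau\D_{r'}+C\tau^{-n}Z^2\qquad(0<\tau\leq1).
\]
Choose $\tau$ to be a small multiple of $(r'-r)^n$, and add $C\D_r$ to both sides. For some $\vartheta<1$ we obtain
\[
 \D_r\leq\vartheta\D_{r'}+C(r'-r)^{-n-n^2}(Z^2+\eps^2).
\]
The standard iteration lemma \cite[Lemma~6.1]{Gi} removes the first term on the right. Therefore
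\begin{equation}\label{eq:cacc}
 \D_R+\int_{B_R}\varphi^2\leq C(Z^2+\eps^2).
\end{equation}

\emph{Step 3: the linearized equation.} For $\psi\in\mathcal H$ put
\[
 \mathcal F(\psi)=\Q(\varphi,\psi)-\Lambda\int G'(U)\psi .
\]
Let $\|\chi\|_{W^{1,\infty}(\R^n)}\leq1$. If $n\geq3$, assume also that $\chi=0$ on $B_\rho$ for some $\rho>0$. We claim that
\begin{equation}\label{eq:EL}
 |\mathcal F(\chi U)|\leq C_\rho\eps .
\end{equation}
The functions $v=(1\pm\eps\chi)u$ belong to $W_0^{1,n}(\Omega)$, however irregular $\Omega$ may be. So \eqref{eq:almost} gives
\begin{equation}\label{eq:ELu}
 \int\bA(\nabla u)\cdot\nabla(\chi u)-\lambda_u\int\chi\,uG'(u)=O(\eps).
\end{equation}
On the support of $\chi$ we have $\int(|\nabla\varphi|^2+|\nabla\varphi|^n)\leq C_\rho(\D+\mathfrak a)\leq C_\rho\eps$. Expand $\bA$ to first order, and use \eqref{eq:rough} and the equation for $U$. Up to $O_\rho(\eps)$, the first term in \eqref{eq:ELu} is
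\[
 \lambda\int\chi\,G'(U)(U+\varphi)+\int_BD\bA(\nabla U)\nabla\varphi\cdot\nabla(\chi U).
\]
By \eqref{eq:taylor} and \eqref{eq:rough}, the subtracted term is, up to $O(\eps)$,
\[
 \lambda\int_B\chi\bigl(G'(U)(U+\varphi)+UG''(U)\varphi\bigr)+\Lambda\int\chi\,UG'(U).
\]
The difference of these two expressions is $\mathcal F(\chi U)$, which proves \eqref{eq:EL}.

\emph{Step 4: duality.} Let $g=\mathbf 1_{B_{R_0}}\operatorname{sgn}\varphi$. By Proposition~\ref{prop:nondeg} and the Lax--Milgram lemma, there are $\psi\in\mathcal H$ and $c\in\R$ with
\[
 \Q(\psi,\cdot)=\int\bigl(g+cG'(U)\bigr)(\cdot)\ \text{ on }\mathcal H,\qquad
 \int G'(U)\psi=-\operatorname{sgn}\Lambda .
\]
Since $L^2(B)$ embeds compactly into the dual of $\mathcal H$, the pair $(\psi,c)$ lies in a compact set that does not depend on $(\Omega,u)$.

Away from the origin this equation is uniformly elliptic, with principal coefficients of class $C^{1,\alpha}$ up to $\partial B$. Its potential term is a H\"older continuous multiple of $\psi/U$. Hardy's inequality at the boundary bounds $\psi/U$ in $L^p$ by $\psi$ in $W^{1,p}$. Iterating the $W^{2,p}$ estimates therefore bounds $\psi$ in $C^{1,\alpha}(\bar B\setminus B_\rho)$. Near $\partial B$ we have $g=0$, and Schauder estimates bound $\psi$ in $C^2$ there. Thus $\psi/U$ is Lipschitz on $\bar B\setminus B_\rho$, with norm at most $C_\rho$. Green's formula and \eqref{eq:rough} give
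\[
 \mathcal F(\psi)=\int g\varphi+c\int G'(U)\varphi+O(\mathfrak t)+|\Lambda|=Z+O(\eps).
\]

If $n=2$, the estimates for $\psi$ hold on all of $\bar B$, and \eqref{eq:EL} gives $Z\leq C\eps$.

If $n\geq3$, let $\eta_\rho$ be a standard cutoff equal to one on $B_\rho$ and supported in $B_{2\rho}$. By Hardy's inequality and compactness, $\|\eta_\rho\psi\|_{\mathcal H}\to0$ as $\rho\to0$, uniformly in $(\Omega,u)$. Apply \eqref{eq:cacc} to estimate $\mathcal F(\eta_\rho\psi)$, and \eqref{eq:EL} to estimate $\mathcal F((1-\eta_\rho)\psi)$. This gives
\[
 Z\leq C\|\eta_\rho\psi\|_{\mathcal H}(Z+\eps)+C_\rho\eps .
\]
Fixing $\rho$ small, we again get $Z\leq C\eps$. Now \eqref{eq:cacc} completes the proof.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:A} and~\ref{thm:B}}
By translation and dilation, the ball in either theorem may be taken to be the unit ball.

\emph{The estimates.} Uniqueness is Corollary~\ref{cor:unique}. Proposition~\ref{prop:fixed} with $\mathfrak a=0$ gives the lower bound for the deficit in Theorem~\ref{thm:A}. If $\Omega=B$ and $\|\nabla u\|_n=1$, then $\mathfrak t=0$, and \eqref{eq:exp} and \eqref{eq:R} give $\lambda|B|\delta\leq\int\mathcal R(\nabla\varphi)\leq C\D$. Applied to $\pm u$, this is the upper bound.

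In Theorem~\ref{thm:B} we have $\mathfrak a=|B|\mathcal A(\Omega)/2\leq C\sqrt\delta$ by Proposition~\ref{prop:asym}. Since $\delta$ is bounded, Proposition~\ref{prop:fixed} gives part~(1). Proposition~\ref{prop:interior} gives part~(2).

\emph{Optimality of $n$.} Fix $\eta\in C_c^\infty(B)$ with $\|\nabla\eta\|_n=1$, and let $u$ be $U+\eps\eta(\cdot/r)$ divided by its gradient norm. As $r\to0$, the $n$-th power of that norm tends to $1+\eps^n$, while $\eta(\cdot/r)\to0$ boundedly almost everywhere. Hence, for $r$ small depending on $\eps$ and $R$,
\[
 \delta(B,u)\leq C\eps^n,\qquad \min_\pm\|\nabla(u\mp U)\|_{L^n(B_R)}\geq\eps/2 .
\]

\emph{Optimality of $2$ and $2n$.} Let $M_\eps=\operatorname{diag}(e^\eps,e^{-\eps},1,\dots,1)$ and $\Omega=M_\eps^{-1}B$, and let $u$ be $U\circ M_\eps$ divided by its gradient norm. That norm is a smooth even function of $\eps$, so $\delta(\Omega,u)\leq C\eps^2$.

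For every ball $B'$ of radius one, the part of $\Omega\setminus B'$ in $\{|M_\eps x|>\frac12\}$ has measure at least $c\eps$. On this set $|\nabla u|\geq c$ and $\nabla U_{B'}=0$. Therefore
\[
 \mathcal A(\Omega)\geq c\eps,\qquad \min_\pm\|\nabla(u\mp U_{B'})\|_n^n\geq c\eps .
\]
So the exponents $2$ and $2n$ cannot be lowered, whichever ball of measure $|\Omega|$ is used for comparison. \qed

\end{document}
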